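# The Ramsey threshold for triangles in random graphs has a limiting constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Friedgut, Rödl, Ruciński and Tetali proved that there is a sharp threshold $c(n)/\sqrt n$ for the property that every red/blue colouring of the edges of $G(n,p)$ contains a monochromatic triangle. Their function $c(n)$ lies between two positive constants, and whether it converges has remained open. We prove that it does. We also show that immediately above the threshold every colouring has $\Omega(n^{3/2})$ monochromatic triangles.

Along the way we prove a limit theorem for every $c>0$ and any number of colours. The number of edges that must be deleted from $G(n,c/\sqrt n)$ to allow a colouring without monochromatic triangles, divided by $n^{3/2}$, converges.

## 1 Introduction

For graphs $G$ and $F$, write
$$G\to(F)_r$$
if no $r$-colouring of the edges of $G$ avoids a monochromatic copy of $F$. We omit $r$ when it equals $2$.

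Łuczak, Ruciński and Voigt [20] showed that $n^{-1/2}$ is the threshold for $G(n,p)\to(K_3)$, and Rödl and Ruciński [28] found the order of the threshold for general graphs. The theory has since been extended to hypergraphs [11, 15, 17] and to asymmetric properties [8, 17]. Sharp thresholds, one of the directions proposed by Gugelmann et al. [17], are much less well understood. The first result for a graph containing a cycle was the following.

**Theorem 1** (Friedgut, Rödl, Ruciński and Tetali [14]). *There are constants $0<c_0<c_1$ and a function $c(n)\in[c_0,c_1]$ such that, for every $\varepsilon>0$,*
$$\lim_{n\to\infty}\Pr[G(n,p)\to(K_3)]=\begin{cases}0&\text{if }p\le(1-\varepsilon)c(n)/\sqrt n,\\ 1&\text{if }p\ge(1+\varepsilon)c(n)/\sqrt n.\end{cases}$$

Schacht and Schulenburg [29] and Friedgut, Kuperwasser, Samotij and Schacht [13] extended Theorem 1 to many other graphs. These proofs rest on Friedgut's criterion [12], which does not compare different values of $n$. The convergence of $c(n)$ is asked for in [13], and for the triangle it is Problem 2.4 in Conlon's survey [10]. Our main result solves this problem.

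**Theorem 2.** *There is a constant $C>0$ such that, for every $\varepsilon>0$,*
$$\lim_{n\to\infty}\Pr[G(n,p)\to(K_3)]=\begin{cases}0&\text{if }p\le(C-\varepsilon)/\sqrt n,\\ 1&\text{if }p\ge(C+\varepsilon)/\sqrt n.\end{cases}$$
*In the second case there is $\delta=\delta(\varepsilon)>0$ such that asymptotically almost surely (a.a.s.) every $2$-colouring has at least $\delta n^{3/2}$ monochromatic triangles.*

The proof uses neither Theorem 1 nor Friedgut's criterion.

### 1.1 The distance to colourability

Let $\operatorname{del}_r(G)$ be the least number of edges whose removal from $G$ leaves a graph $G'\not\to(K_3)_r$. Theorem 2 follows from two independent results.

**Theorem 3.** *For every $r\ge1$ and $c>0$ the limit*
$$d_r(c)=\lim_{n\to\infty}n^{-3/2}\,\mathbb E\operatorname{del}_r\big(G(n,c/\sqrt n)\big)$$
*exists.*

**Theorem 4.** *If $0<c<c'$ and $\mathbb E\operatorname{del}_2(G(n,c'/\sqrt n))=o(n^{3/2})$, then a.a.s. $G(n,c/\sqrt n)\not\to(K_3)$.*

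This division follows the recent work on random $k$-SAT. There the threshold was shown to converge by Carenini [7]. A second proof [24, 25] combines the limit theorem of Bayati, Gamarnik and Tetali [5] with a deletion argument. Zakharov [30] treats hypergraph $2$-colouring.

Those arguments add independent constraints one at a time, and their interpolation needs convexity. Triangles of $G(n,p)$ cannot be added independently. Moreover, a colouring may favour a partition of the vertices, and triangle density is not convex.

### 1.2 Planting meets the first moment

To prove Theorem 3 we extract a finite description of a good colouring, called a *template*, from one sequence of values of $n$. We then plant it at every large $n$. This succeeds if the planted graph is close to $G(n,p)$ in relative entropy, as in the planting arguments of Achlioptas and Coja-Oghlan [1].

If the planted graph is not close, then an observer can learn something about the planted colouring. We turn what the observer learns into a local labelling rule whose output is exponentially unlikely to exist in $G(n,p)$. We then move a few edges of the original random graph so that the rule applies to it, which gives a contradiction.

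The exponent of the first moment is an analogue of Bowen's $f$-invariant [6], and templates play the role of his Markov approximations. See also the entropy inequalities of Backhausz and Szegedy [4]. We use pinning [9, 22], the Aizenman–Sims–Starr scheme [2], Marton's coupling [21] and Rödl's nibble [27]. In our interpolation, symmetry and concentration replace convexity, as they do in Ho's theorem [18] on Gaussian spin glasses.

In Section 2 we deduce Theorem 2. In Section 3 we reduce Theorem 3 to four lemmas, which are proved in Sections 4–6. Section 7 contains the proof of Theorem 4, and Section 8 some open questions.

## 2 Proof of Theorem 2

Throughout, $M=n^{3/2}$ and $p=c/\sqrt n$. We write $H$ for entropy and $I$ for mutual information. Logarithms are natural, and we ignore rounding.

Let $X$ be a function of $G(n,p)$ and of independent marks on its edges. If changing one pair changes $X$ by at most $\lambda$, then the Bernstein form of the bounded differences inequality gives
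$$\Pr[|X-\mathbb EX|\ge\lambda t]\le2\exp\big(-\Omega(t^2/(M+t))\big).\tag{1}$$

*Proof of Theorem 2.* The function $d_2$ is non-decreasing. Put $C=\sup\{c:d_2(c)=0\}$. By [28], a.a.s. $G(n,c/\sqrt n)\not\to(K_3)$ for small $c$, and a.a.s. $G(n,c/\sqrt n)\to(K_3)$ for large $c$. Hence $C>0$ and, by Theorem 4, $C<\infty$.

Theorem 4 also gives the 0-statement. For $c>C$, (1) shows that a.a.s. $\operatorname{del}_2\ge d_2(c)M/2$. Every colouring has at least $\operatorname{del}_2$ monochromatic triangles. ∎

## 3 Proof of Theorem 3

Fix $c$, $r$ and a large integer $q$. The *mark* of a vertex $u\in[n]$ is $u/n$. Split $[n]$ into $q$ equal intervals, the *classes*. For a multiple $N$ of $q$, also split it into $N$ equal intervals, the *cells*.

In Sections 3–6, graphs have no edges inside classes, and $P$ is the law of $G(n,p)$ with such edges removed. The removal decreases $\mathbb E\operatorname{del}_r$ by $O(M/q)$.

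The *kind* of a pair of vertices is its pair of classes $(i,j)$, where $i<j$. Kinds are ordered lexicographically. A *cherry* on $uv$ is a path $uwv$. It is *lower* if the class of $w$ precedes those of $u$ and $v$. A triangle is *owned* by its edge of last kind, so its other two edges form a lower cherry on the owner.

A sequence of edge sets has *kernel* $f$, a bounded symmetric function on $[0,1]^2$, if
$$e(A,B)=M\int_{A\times B}f+o(M)$$
uniformly over vertex sets $A,B$. The sequence is *regular* if $f$ is constant on each pair of cells.

**Definition 5.** A *template* $\mathcal T$ consists of a number $N$ of cells, finitely many *labels* $a$ with densities $\rho_a>0$, and finitely many *types* $\theta$ with densities $\nu_\theta>0$.

- A label specifies three cells in distinct classes. The three pairs of these cells are its *sides*.
- A type specifies a pair of cells and a set $\partial\theta$ of labels with this side. The third cells of these labels lie in distinct classes.
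- On each pair of cells from distinct classes, the types have total density $c/N^2$.
- On each side of a label $a$, the types with $a\in\partial\theta$ have total density $\rho_a$.

An object of type $\theta$ has one *slot* for each $a\in\partial\theta$. The *port* of the slot records only its three cells and its side. The *shape* of $\theta$ records its pair of cells and its ports. Put
$$F(\mathcal T)=\sum_\theta\nu_\theta\log\frac{c}{N^2\nu_\theta}+\sum_a\rho_a\log\frac{N^3\rho_a^2}{e^2}-\binom q3\frac{c^3}{q^3}.$$

We attach three further notions to a template.

*The tree.* Start from an edge whose type is drawn proportionally to $\nu$. On every unused slot $a$, attach a triangle with label $a$ and a new vertex. Draw the types of the two new edges independently, proportionally to $\nu$, among the types having $a$ on the appropriate side. Continue indefinitely, and give the vertices independent uniform marks in their cells.

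Distances between edges are counted in triangles. The *half-tree behind a slot* is the component of its edge once the triangle in that slot is forgotten.

*The abstract model.* Take $\nu_\theta M$ *points* of each type $\theta$, in uniformly random order. For each label $a$, group its slots uniformly at random into *triples* with one slot from each side. An observer sees only the shapes and the triples. Writing $\boldsymbol\theta$ for the sequence of types, put
$$h(\mathcal T)=\limsup_{M\to\infty}H(\boldsymbol\theta\mid\text{observation})/M.$$

*Realisations.* A sequence of graphs *$\varepsilon$-realises* $\mathcal T$ if the following holds after deleting $o(M)$ edges. One can give types to all edges, and labels to all but $(\varepsilon+o(1))M$ triangles, consistently with the cells, so that:

- the edges of type $\theta$ form a regular set of size $(\nu_\theta+o(1))M$;
- the labelled triangles on an edge of type $\theta$ carry distinct labels from $\partial\theta$, and for all but $o(M)$ edges they carry all of $\partial\theta$.

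The realisation is *strong* if, in addition, the edges with any given typed neighbourhood of bounded depth form a regular set, with the same frequency as in the tree. Neighbourhoods here use labelled triangles only. Families of graphs have one of these properties if every choice of members does.

Finally, $\mathcal T$ is *coloured* if each type has a colour in $\{0,\dots,r\}$, and no label occurs in types of the same non-zero colour on all three sides. Let $b(\mathcal T)$ be the total density of the types of colour $0$.

**Lemma 6.** *If families $\mathcal G_n$ $\varepsilon$-realise $\mathcal T$, then for large $n$*
$$\log P(\mathcal G_n)\le\big(F(\mathcal T)+O_c(\varepsilon\log\tfrac1\varepsilon)\big)M.$$

**Lemma 7.** *Every coloured template satisfies*
$$\limsup_{n\to\infty}\mathbb E_P\operatorname{del}_r/M\le b(\mathcal T)+\sqrt{c\,(h(\mathcal T)-F(\mathcal T))_+}.$$

**Lemma 8.** *For every $\mathcal T$ and $\gamma>0$ there is a template $\mathcal T'$ with $F(\mathcal T')\le F(\mathcal T)-h(\mathcal T)+\gamma$ such that every sequence which strongly $\varepsilon$-realises $\mathcal T$ also $\varepsilon$-realises $\mathcal T'$.*

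**Lemma 9.** *For every $\varepsilon>0$ and all large $q$ there is a coloured template $\mathcal T$ with*
$$b(\mathcal T)\le\liminf\mathbb E_P\operatorname{del}_r/M+\varepsilon$$
*which, along a subsequence, is strongly $\varepsilon$-realised by families with $P(\mathcal G_n)\ge e^{-\varepsilon M}$.*

*Proof of Theorem 3.* Take $\mathcal T$ from Lemma 9, and $\mathcal T'$ from Lemma 8 with $\gamma=\varepsilon$. Lemma 6 gives $F(\mathcal T')\ge-O_c(\varepsilon\log\frac1\varepsilon)$, so
$$h(\mathcal T)-F(\mathcal T)\le O_c(\varepsilon\log\tfrac1\varepsilon).$$
By Lemma 7, the upper and lower limits of $\mathbb E\operatorname{del}_r(G(n,p))/M$ differ by $O_c\big(\sqrt{\varepsilon\log(1/\varepsilon)}+1/q\big)$. This can be made arbitrarily small. ∎

## 4 Cherries and the first moment

### 4.1 Cherries are Poisson

The first lemma holds simultaneously for all labellings of the edges. Its sampling step is a form of regularity inheritance [16].

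**Lemma 10.** *For all $K,\delta>0$ there is $\varepsilon>0$ such that, for large $n$, every graph outside a family of probability $e^{-KM}$ has the following property.*

*Let $E_1,\dots,E_K$ be disjoint edge sets of maximum degree at most $K\sqrt n$. Let $0\le f_a\le K$ satisfy $|e_{E_a}(A,B)-M\int_{A\times B}f_a|\le\varepsilon M$ for all $A,B$. Put*
$$\lambda_{ab}(x,y)=\int_0^1f_a(x,z)f_b(y,z)\,dz.$$
*Let $A,B$ lie in two distinct classes, and let $k_{ab}\ge0$ be integers. Then the number of pairs in $A\times B$ having exactly $k_{ab}$ cherries in $E_a\times E_b$, for all $a,b$, is within $\delta n^2$ of*
$$n^2\int_{A\times B}\prod_{a,b}\Pr[\operatorname{Po}(\lambda_{ab})=k_{ab}].$$

*Proof.* Fix the two classes. We start with a sampling fact. Let $E$ be a matrix indexed by these classes, with entries in $[-1,1]$ and sum at most $\varepsilon n^2$ on every rectangle. Call $A\times B$ *bad* if $|A|,|B|\le K\sqrt n$ and $E$ sums to more than $\delta n$ on it. We claim that, for any $K'$ and sufficiently small $\varepsilon$, the neighbourhood of a vertex in a third class contains a bad rectangle with probability at most $e^{-K'\sqrt n}$.

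The neighbourhood contains at most $e^{2c\sqrt n}$ rectangles in expectation. So it suffices to consider uniformly random ordered sets $A,B$ of given sizes, which must be at least $\delta\sqrt n/K$.

Put $t=\delta/(4K^2)$ and $s=\delta\sqrt n/(Kk)$. Let $Z$ be the product of $1+tE(u,v)$ over the first $s$ diagonal $k\times k$ blocks. Removing one factor at a time shows that each block, given the earlier ones, has expectation at most $1+O_k(\varepsilon)+o(1)\le2$.

If the rectangle is bad, $E$ has mean at least $4t$ on it. With probability at least $2t$ over the orderings, its mean on the blocks is then at least $2t$, which gives $\log Z\ge sk^2t^2$. Hence the rectangle is bad with probability at most $2^se^{-sk^2t^2}/(2t)$. Taking $k$ large proves the fact.

By the weak regularity lemma we may assume that the $f_a$ come from a list of $e^{O(n)}$ step functions. We may also assume that the graph has $O(M)$ edges. At the price of a factor $e^{O(M)}$ in probability, we can therefore fix the $f_a$ and assign the edges to the sets $E_a$, or to none, independently at random.

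Fix numbers $z_{ab}\in[0,1]$. Expose, in increasing order, the stars from the outside vertices $w$ to the two classes. Let $B_w(u,v)=z_{ab}$ if $uw\in E_a$ and $vw\in E_b$, and let it be $0$ otherwise. Then
$$A_w:=\prod_{w'<w}(1-B_{w'})=1-\sum_{w'<w}A_{w'}B_{w'}.$$
Let $\lambda_w$ be $\sum z_{ab}\lambda_{ab}$ with the integral stopped at $w/n$. Let $P_k$ be the Taylor polynomial of $e^{-\lambda}$ of degree $k$.

We show by induction on $k$ that, for all $w$, the sums of $(-1)^k(A_w-P_k(\lambda_w))$ over rectangles are at most an arbitrarily small multiple of $n^2$. This is clear for $k=0$. For the induction step, write
$$(-1)^{k+1}\big(A_w-P_{k+1}(\lambda_w)\big)=\sum_{w'<w}(-1)^k\big(A_{w'}-P_k(\lambda_{w'})\big)B_{w'}+(-1)^k\Big(\sum_{w'<w}P_k(\lambda_{w'})B_{w'}-\int_0^{\lambda_w}P_k\Big).$$

The sampling fact, after rescaling, bounds the terms of the first sum. It fails for more than $\delta n$ vertices $w'$ with probability at most $2^ne^{-\delta K'M}$, and each failure contributes $O(n)$.

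For the second term, round $w'/n$ to a grid. The function $P_k(\lambda_{w'})$ is an average of bounded products $g(u)g'(v)$. So this term is small by the assumed bounds on the degrees and on $e_{E_a}(A,B)$.

Thus the generating function of the cherry counts approaches the Poisson one, at any prescribed finite set of points $(z_{ab})$. The lemma follows from the continuity theorem for generating functions. ∎

Lemma 10 holds a.a.s. for every random graph whose law is at most $e^{O(M)}P$. By weak regularity it applies to arbitrary subsets of a set with a bounded kernel, with kernels that may depend on $n$.

### 4.2 Placing edges

Fix a kind. Let $G$ be a regular graph consisting of edges of earlier kinds, with maximum degree $O(\sqrt n)$, to which Lemma 10 applies. Let $\Lambda=O(1)$ be the limiting mean number of lower cherries on a pair in a given pair of cells.

We are given finitely many disjoint regular edge sets $S_j$, the *supplies*. Each lies in one pair of cells and has size $(s_j+o(1))M$, where $s_j>0$. A *demand* is a pair of cells of our kind, together with a list of pairs $(j,j')$ of supplies that form lower cherries through distinct classes.

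Suppose that $O(M)$ new edges have demands, and that asymptotically no supply is demanded more often than its size. Split the new edges at random into $1/\tau$ equal rounds. Initially all supply edges are *free*.

A pair is *valid* for a demand if it lies in the prescribed cells, has one cherry of free edges for each listed $(j,j')$, and has no other lower cherry. In each round, every new edge independently chooses a uniform valid pair. The edges of the chosen cherries then cease to be free. Two new edges *clash* if they use the same supply edge.

If there are fewer than half as many valid pairs as (2) below guarantees, the edge chooses a uniform pair in its cells instead. In expectation $O(n)$ pairs are chosen twice, and we disregard the repetitions.

**Lemma 11.** *A.a.s. the following hold.*

(i) *In each round the free parts of the supplies are regular. If their sizes are $s'_jM$, the number of valid pairs is*
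$$(1+o(1))\frac{n^2}{N^2}\,e^{-\Lambda}\prod_{(j,j')}N^3s'_js'_{j'}.\tag{2}$$
*The geometric mean of $s'_j$ over the rounds is at least $s_j/e-o(1)$.*

(ii) *A fraction $O(\tau\log\frac1\tau)$ of the new edges clash.*

(iii) *Fix beforehand any labelling of $G$ with boundedly many values. For a uniform valid pair, the marks of its ends and of the middle vertices are asymptotically uniform in their cells. Given these marks, the values on the edges used are asymptotically independent, with the laws given by their kernels. For all but $o(M)$ free edges, conditioning on the use of that edge gives the corresponding conditional law.*

*Proof.* Assume inductively that, on the free part of each supply, all the kernels are one constant multiple of the original kernels. Lemma 10 then gives (2) and the unconditional part of (iii).

Now refine the labelling by an arbitrary set $Y$ of free edges of one supply. Lemma 10 shows that $Y$ is used with probability proportional to its size, and that the remaining data then have the stated law. Take for $Y$ the edges that deviate in a given direction. This proves the conditional part of (iii). It also shows that all but $o(M)$ free edges of a supply survive the round with asymptotically the same probability.

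The choices in a round are independent, and each changes any edge count by $O(1)$. So deviations of order $M$ have probability $e^{-\Omega(M)}$, and a union bound over the $4^n$ pairs $A,B$ completes the induction.

Before round $i$, at least a fraction $1-(i-1)\tau-o(1)$ of each supply is free. This gives (ii) and the last statement of (i). ∎

*Proof of Lemma 6.* Allowing $o(M)$ additional edges multiplies probabilities by $e^{o(M)}$. So we may delete the exceptional edges, as well as the $o(M)$ edges at vertices of degree above $2c\sqrt n$. We may also assume that Lemma 10 applies.

Order the edges of a typed graph by kind, and randomly within each kind. In almost all orders, after a fraction $t$ of a kind has been placed, the unused slots for a label $a$ owned by that kind form regular sets of size $(1-t+o(1))\rho_aM$.

We count such ordered graphs edge by edge. The number of positions for an edge is given by (2). Since $\int_0^1\log(1-t)\,dt=-1$, each labelled triangle contributes $N^3\rho_a^2/e^2$ on geometric average. The exponents $\Lambda$ add up to $\binom q3c^3q^{-3}M$.

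For an edge that owns unlabelled triangles, omit the factor $e^{-\Lambda}\ge e^{-c^2}$ and specify which of its cherries are labelled. Together with the choice of these edges, this costs $\exp(O_c(\varepsilon\log\frac1\varepsilon)M)$. The $o(M)$ edges with missing triangles cost $e^{o(M)}$.

Finally, divide by $\prod_\theta(\nu_\theta M)!$ to forget the order, and multiply by the probability $p^me^{-m+o(M)}$ of a graph with $m=\sum\nu_\theta M$ edges. Stirling's formula gives the stated bound. ∎

## 5 Planted colourings

In this section constants may depend on $\mathcal T$.

### 5.1 Posterior distributions

Consider $m=O(M)$ points with hidden types, and an observation $O$. Fix a small $\zeta>0$. Choose $\xi$ uniformly from $[0,\zeta]$ and *pin* each point independently with probability $\xi$, that is, add its type to $O$. The observer knows $\xi$, and entropies and error terms are averaged over it.

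The *value* of a point is its type, and the value of a slot is its label. The *posterior* $\mu$ of a point or slot is the law of its value given $O$. When we count posteriors, we first round them at random to an arbitrarily fine grid.

**Claim 12.** *In the abstract model, hide $\varepsilon M$ triples, or change the numbers of points and triples of each sort by at most $\varepsilon M$. Then $H(\boldsymbol\theta\mid O)$ changes by $O(\varepsilon\log\frac1\varepsilon)M+o(M)$.*

*Proof.* The hidden triples will always be chosen either at random or as the triples in a given set of slots on one side. Naming their slots and giving the types of their points costs $O(\varepsilon\log\frac1\varepsilon)M$. Given this, the way those slots are grouped is independent of everything else.

Deleting random points or triples leaves an abstract model, conditionally on the resulting numbers. These numbers have entropy $O(\log M)$. So any two models as in the claim reduce to a common one. ∎

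**Claim 13.**

(a) *Revealing a variable $Y$ with $H(Y\mid O)=o(M)$ changes the posteriors by $o(1)$ on average.*

(b) *Let $S$ be a set of points and slots, chosen independently with observed probabilities at most $\delta$. Revealing their values changes the posteriors by $O(\sqrt{\delta/\zeta})$ on average. Moreover,*
$$\Gamma:=\sum_{s\in S}H(\theta_s\mid O)-H(\theta_S\mid O)$$
*has expectation $O(\delta^2M/\zeta)$.*

*Proof.* The function $g(\xi)=m^{-1}\sum_vH(\theta_v\mid O_\xi)$ is bounded and non-increasing. So $g(\xi)-g(\xi+\delta)$ has average $O(\delta/\zeta)$.

For (a), pin further points at rate $\delta$, in random order and independently of $Y$. The chain rule gives
$$H(Y\mid O)\ge\delta\Big(m\,g(\xi+\delta)-\sum_vH(\theta_v\mid O,Y)\Big).$$
Let $\delta\to0$ slowly and apply Pinsker's inequality.

For (b), revealing the values in $S$ is less informative than raising $\xi$ by $O(\delta)$. This gives the first statement. It also gives the second, because
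$$H(\theta_S\mid O)\ge\sum_{s\in S}H(\theta_s\mid O,\theta_{S-s}).\qquad∎$$

Call a random construction *stable* if it has the following properties.

- It takes $O(1)$ steps per point, each with $M^{O(1)}$ possible outcomes.
- Changing one step changes $O(1)$ entries of the observation.
- On a set of runs of probability $1-o(1)$, changing $j$ earlier steps at other points changes the law of the next step by $O(j/M)$ in total variation.

Three sorts of step have the last property: independent choices, uniform choices from $\Omega(M)$ free slots, and the choices of Section 4.2. For the third, note that a changed edge affects $O(\sqrt n)$ of the $\Omega(n^2)$ valid pairs.

**Claim 14.** *In a stable construction, the empirical laws of the pairs (value, posterior) are asymptotically deterministic. Suppose also that some points have positions, and that the construction is invariant under permutations within cells. Then the placed points with given data and given rounded posterior a.a.s. form regular sets.*

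*Proof.* Let $Y$ be a function of the run with $H(Y)=O(M^{2/3})$. Following Marton, couple the run conditioned on $Y$ with an unconditioned run, one step at a time.

The relative entropies of the steps add up to at most $H(Y)$. By the inequalities of Pinsker and Gronwall, the runs differ in $O(\sqrt{MH(Y)})$ steps in expectation, up to the first time one of them becomes atypical. Hence a.a.s. they differ in at most $M^{0.9}$ steps.

On this event each observation has a description of length $o(M)$ given the other. By Claim 13(a), the posteriors in the two runs differ by $o(1)$ on average.

Now let $Y$ record the sign of the deviation from the mean that we wish to bound. For the second statement, let it also record the worst pair of vertex sets $A,B$. The second run is independent of $Y$, so the deviation is $o(M)$. By symmetry, the mean count on $A\times B$ within a pair of cells is proportional to $|A||B|$. ∎

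The *prior* at a port is $\rho$, normalised on the labels of that port. A *channel* $\pi$ gives, for each port, a joint law of $(a,\mu)$ in which $a$ has the prior law and $\Pr[a\mid\mu]=\mu(a)$.

Suppose that some objects, the *centres*, must pick slots from *pools*, with one pool per port. A centre has a hidden value $\theta$, a posterior $\mu_0$ and an observed list of ports. At these ports it must pick slots whose labels $a_1,\dots,a_d$ are determined by $\theta$. No slot is picked twice.

Assume that the empirical laws are asymptotically deterministic, and that the pools are described by a channel $\pi$. Assume also that the labels demanded at each port asymptotically have the prior law.

In the *ideal law* of a centre, the posteriors $\mu_1,\dots,\mu_d$ of its slots are drawn independently from $\pi$ given $a_1,\dots,a_d$. Let $k$ be the relative entropy of the ideal law of $(\mu_0,\dots,\mu_d)$ with respect to $\operatorname{law}(\mu_0)\otimes\pi_1\otimes\dots\otimes\pi_d$. The density is
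$$\sum_\theta\mu_0(\theta)\prod_j\frac{\mu_j(a_j)}{\operatorname{prior}(a_j)},$$
so $k$ is a bounded continuous function of these laws. Put
$$\mathcal I=\sum_{\text{centres}}\Big(\sum_jH(\operatorname{prior}_j)-k\Big).$$

**Claim 15.** *Let $\Gamma$ be as in Claim 13, for the set of all centres and pool slots. If the picks a.a.s. have the ideal empirical law, then*
$$I(\text{picks};\text{values}\mid O)\ge\mathcal I-\Gamma-o(M).$$
*If they are uniformly random subject to the labels, then also*
$$I(\text{picks};\text{values}\mid O)\le\mathcal I+o(M).$$

*Proof.* Write $H_j$ for $H(a\mid\mu)$ in the $j$th pool. The chain rule gives
$$H(\mu_1,\dots,\mu_d\mid\mu_0)=\sum_jH(\mu_j\mid a_j)+I(\theta;\mu_1,\dots,\mu_d\mid\mu_0).$$
Summing over the centres, we obtain
$$\mathcal I=\sum_{\text{centres}}\Big(H(\theta\mid\mu_0)+\sum_jH_j-H(\theta\mid\mu_0,\dots,\mu_d)\Big)+o(M).\tag{3}$$

Before the picks are seen, the entropy of the values in the centres and pools is the sum of their separate entropies minus $\Gamma$. Afterwards it is at most $\sum H(\theta\mid\mu_0,\dots,\mu_d)$ plus the separate entropies of the unused slots. With (3) this proves the lower bound.

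For the upper bound, let $W$ be the number of systems of picks that respect the ports. Given the values, the entropy of the picks is
$$\log W-\sum_{\text{centres}}\sum_jH(\operatorname{prior}_j)+o(M).$$
Uniform picks a.a.s. have the ideal empirical law. By Stirling's formula, at most a fraction $\exp(-\sum k+o(M))$ of the $W$ systems produce that law of posteriors. So, given $O$, the entropy of the picks is at most $\log W-\sum k+o(M)$. ∎

### 5.2 Proof of Lemma 7

**The construction.** Let $L=\zeta^{-4}$. Give each pair of cells from distinct classes $cM/N^2$ points, with independent types drawn proportionally to $\nu$.

Each point gets a uniform *number* in $[L]$. It is *idle* if this number exceeds $(1-2\zeta)L$. Each slot on a non-owning side gets a uniform number in $[(1-\zeta)L]$.

A *batch* consists of the non-idle points with a given kind and number. Its supplies are the slots with the same number, sorted by label and side. There are two ways of treating a batch.

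- *Geometrically:* place its points as in Section 4.2, with $\tau$ tiny in terms of $L$.
- *Abstractly:* each point picks the slots it needs uniformly, without replacement.

We go through the batches in order of kind. When a kind has been placed, its idle points receive uniform positions in their cells.

In the $j$th *hybrid*, the first $j$ batches are geometric and the rest are abstract. The observer sees shapes, numbers, pins, positions and abstract picks. Every hybrid is stable.

**One step.** Hybrids $j-1$ and $j$ differ in one batch. Let $O$ be everything else that is observed. Given the types and the earlier positions, this batch is independent of the later ones, since different batches use different slots.

The points and supplies of the batch form a random subset, of rate $O(1/(\zeta L))$, of the points and slots of the same sorts that are not used in $O$. Claim 13(b) therefore gives $\Gamma=O(M/(\zeta^3L^2))$.

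By Claim 14 and Lemma 11(iii), the geometric picks have the ideal empirical law, apart from clashes. The positions determine the picks. By Claim 15, the geometric batch thus reveals at least as much about the types as the abstract batch, up to $O(M/(\zeta^3L^2))$.

There are $O(L)$ batches, so the total error is $O(\zeta M)$. Hybrid $0$ is the abstract model with $O(\zeta M)$ triples hidden and with some additional observations. Let $\mathbf x$ be the positions in the last hybrid. Claim 12 now gives
$$H(\boldsymbol\theta\mid\mathbf x,\text{shapes},\text{numbers})\le\big(h(\mathcal T)+O(\zeta\log\tfrac1\zeta)\big)M.\tag{4}$$

**The entropy of the positions.** By Lemma 11(i),
$$H(\mathbf x,\boldsymbol\theta,\text{numbers})\ge m\log(n^2/N^2)+m\log L+\big(F(\mathcal T)-O(\zeta\log\tfrac1\zeta)\big)M.$$
Here the two slot numbers of each triangle cancel the factor $L^{-2}$ in (2).

The positions and the numbers of the points determine the shapes and slot numbers, except at $O(\zeta M)$ points. Hence
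$$H(\text{shapes},\text{numbers}\mid\mathbf x)\le m\log L+O(\zeta\log\tfrac1\zeta)M.$$
Together with (4), this shows that the relative entropy of $\mathbf x$ with respect to independent uniform positions is at most
$$\big(h(\mathcal T)-F(\mathcal T)+O(\zeta\log\tfrac1\zeta)\big)M.$$

Every triangle owned by a non-idle edge carries a label. So the planted graph satisfies $\operatorname{del}_r\le(b(\mathcal T)+O(\zeta))M$.

Marton's inequality states that a law at relative entropy $D$ from a product of $m$ laws can be coupled with it so that at most $\sqrt{mD/2}$ coordinates differ in expectation. Uniform positions give a graph within $o(M)$ edges of a sample of $P$. Since $m\le cM/2$, letting $\zeta\to0$ proves the lemma. ∎

### 5.3 Proof of Lemma 8

Let $\bar\nu_\theta$ be the total density of the types with the shape of $\theta$. Let $\bar\rho_a$ be the total density of the labels with the cells of $a$. Put
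$$H_\nu=\sum_\theta\nu_\theta\log\frac{\bar\nu_\theta}{\nu_\theta},\qquad H_\rho=\sum_a\rho_a\log\frac{\bar\rho_a}{\rho_a},\qquad F_0(\mathcal T)=H_\nu-2H_\rho .$$
The difference $F-F_0$ depends only on the densities of the shapes, and $\mathcal T'$ will have the same shape densities as $\mathcal T$. So it suffices to work with $F_0$.

We use the quantity $k$ for two sorts of centre.

- An *edge* of known shape picks the two opposite slots for each of its slots. Let $K_{\rm e}(\pi)$ be the sum of $k$ over shapes, weighted by density.
- A *triangle* with known cells picks three slots. Define $K_{\rm t}(\pi)$ in the same way.

Write $\pi\preceq\pi'$ if the output of $\pi$ can be simulated from that of $\pi'$. Equivalently, the posteriors can be coupled as a martingale. In that case
$$\mathbb E\|\mu'-\mu\|^2=Q(\pi')-Q(\pi),\qquad\text{where }Q(\pi)=\mathbb E\|\mu\|^2,$$
with both sides summed over the ports. The functions $K_{\rm e}$ and $K_{\rm t}$ are monotone in this order.

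Let $\mathsf B_\xi\pi$ be the channel giving the posterior of a slot from the following data:

- the shape of its point;
- with probability $\xi$, the type of that point;
- for each other slot of the point, independently with probability $1-\zeta$, outputs of $\pi$ at the two opposite slots.

The map $\mathsf B_\xi$ is continuous and monotone in both $\pi$ and $\xi$.

**Claim 16.** *If $\zeta$ is small enough, there are $\xi_0<\xi_1\le\zeta$ and channels $\pi_0\preceq\pi_1$ such that $\pi_i=\mathsf B_{\xi_i}\pi_i$ and*
$$K_{\rm e}(\pi_0)-2K_{\rm t}(\pi_1)\ge h(\mathcal T)-F_0(\mathcal T)-\gamma/2.$$

*Proof.* Take $\sum\nu_\theta M$ points with independent types. Add $(1-\zeta)\sum\rho_aM$ triples with independent labels, each picking free slots uniformly. This construction is stable. Let $\mathsf H(M)$ be the conditional entropy of the types.

By Claim 12, $\limsup\mathsf H(M)/M\ge h-O(\zeta\log\frac1\zeta)$. So for each $\varepsilon>0$ there are arbitrarily large $M$ with
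$$\mathsf H((1+\varepsilon)M)-\mathsf H(M)\ge\varepsilon M\big(h-O(\zeta\log\tfrac1\zeta)\big).\tag{5}$$

In the larger model, call the first $\sum\nu_\theta M$ points *old*. The *base* consists of these points and the triples among them. Let $H_*$ be its conditional entropy, and let $\pi$ be the channel of its free slots, given by Claim 14.

Up to $O(\varepsilon^2M)$ triples, the larger model is the base with the new points attached as edge centres. To the same accuracy, the smaller model is the base with $2\varepsilon(1-\zeta)\sum\rho_aM$ triangle centres attached.

In both cases take the slots actually used as the pools. Their labels have typical frequencies, so they differ in $o(M)$ elements from an independent random subset of rate $O(\varepsilon/\zeta)$. Claims 12, 13 and 15 give, up to $O_\zeta(\varepsilon^2\log\frac1\varepsilon)M$,
$$\begin{aligned}\mathsf H((1+\varepsilon)M)-H_*&=\varepsilon M\big(H_\nu-6H_\rho+K_{\rm e}(\pi)+O(\zeta)\big),\\ \mathsf H(M)-H_*&=-2\varepsilon M\big(2H_\rho-K_{\rm t}(\pi)+O(\zeta)\big).\end{aligned}$$
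By (5), the average of $K_{\rm e}(\pi)-2K_{\rm t}(\pi)$ over $\xi$ is at least $h-F_0-\gamma/8$, if $\zeta$ and then $\varepsilon$ are small.

Next we show that $\pi$ is nearly a fixed point. By (3) and the upper bound in Claim 15, the conditional entropy of the new types in the larger model is at least
$$\sum H(\theta\mid\mu_0,\dots,\mu_d)-O_\zeta(\varepsilon^2\log\tfrac1\varepsilon)M.$$
By subadditivity and Pinsker's inequality, the posterior of a typical new point is close to the one computed from $\mu_0,\dots,\mu_d$ alone. So the free slots of new points have a channel close to $\mathsf B_\xi\pi$.

By Claim 13, the free slots of old points have a channel close to $\pi$. Old and new points are exchangeable. Hence the average distance between $\pi$ and $\mathsf B_\xi\pi$ tends to zero with $\varepsilon$.

Since $K_{\rm e}-2K_{\rm t}$ is bounded, it is at least $h-F_0-\gamma/4$ for a fraction $\Omega(\gamma)$ of the values of $\xi$. The channel $\pi$ increases with $\xi$. So, for a small fixed $\delta$, raising $\xi$ by $\delta$ raises $K_{\rm t}$ by at most $\gamma/4$, outside a much smaller fraction of values.

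Choose $\xi_0$ and $\xi_1=\xi_0+\delta$ with these two properties, such that both channels are nearly fixed. Let $\varepsilon\to0$ and use compactness. ∎

Now consider the tree of $\mathcal T$. Pin each edge with probability $\xi$, and *ignore* each triangle with probability $\zeta$. We say that the tree is *decorated* by these choices. The *visible part* of a half-tree consists of the shapes, pins and ignore marks that can be reached without crossing an ignored triangle.

**Claim 17.** *For some $\xi\in(\xi_0,\xi_1)$, every slot $s$ can be given a message $\mu_s$ with the following properties.*

(a) *The message is a measurable function of the typed, decorated half-tree behind $s$.*

(b) *It is the posterior of $s$ given the visible part and all messages in it that point towards $s$. Its channel is $\preceq\pi_1$.*

(c) *There is a finite-valued function of $\mu_s$, the* seed *of $s$, whose channel is $\succeq\pi_0$. Moreover, $\mu_s$ is determined by the visible part and the seeds strictly behind $s$.*

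*Proof.* For $\xi\in(\xi_0,\xi_1)$ the channels $\mathsf B_\xi^k\pi_0$ increase to a fixed point $\pi_\xi\preceq\pi_1$. These fixed points increase with $\xi$. Fix a point $\xi$ at which $Q(\pi_\xi)$ is continuous.

Draw messages from $\pi_\xi$ at depth $k$ of a half-tree, and compute posteriors towards the root. These laws are consistent as $k$ grows, so they define messages satisfying (b).

For (a), let $V_k$ be the mean variance of the root message $\mu$, given the typed, decorated tree to depth $k$. Under this conditioning the boundary messages are independent.

Raise the pinning rate to $\xi+\delta$, and recompute the root message $\mu^+$ from the same boundary messages. Then
$$\mathbb E\|\mu^+-\mu\|^2\le Q(\pi_{\xi+\delta})-Q(\pi_\xi).$$
The message $\mu^+$ does not depend on boundary messages lying behind a pin. A given non-empty set of boundary slots has such a member with probability at least $1-(1-\delta)^k$. The Efron–Stein decomposition of $\mu$ therefore gives
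$$\mathbb E\|\mu^+-\mu\|^2\ge\big(1-(1-\delta)^k\big)V_k.$$
Letting $k\to\infty$ and then $\delta\to0$ shows that $V_k\to0$. This proves (a).

For (c), put $\varpi=\mathsf B_{\xi_0}\pi_\xi\succeq\pi_0$. The channel $\pi_\xi$ is obtained from $\varpi$ by revealing the label with some probability $\delta>0$.

Partition each open face of the simplex into finitely many small parts $U$ and one remainder. Choose the parts so that $\mu\ge(1-\delta/2)b_U$ on $U$, where $b_U$ is the $\varpi$-barycentre of $U$. Fix one such part of positive mass in each face of positive mass, and make the mass of the remainder tiny in terms of it. The seed is the part containing $\mu_s$.

Write each $\mu\in U$ as $(1-\delta)b_U$ plus a vector that is at least $\delta b_U/2$. From these vectors in the fixed part, extract the barycentre of the remainder, with total weight $1-\delta$ times the mass of the remainder. Split everything else into vertices of the simplex. This is a martingale step from $\varpi$ to the channel of the seed, which is therefore $\succeq\pi_0$.

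The posterior of $s$ given the visible part and the seeds at depths $1,\dots,k$ is a conditional expectation of $\mu_s$. Its channel is $\succeq\mathsf B_\xi^k\pi_0$, which tends to $\pi_\xi$. So this posterior converges to $\mu_s$, which proves (c). ∎

*Proof of Lemma 8.* The *record* of a slot consists of its visible part to depth $k$, together with the seeds in it that point towards the slot, including its own.

Give each triangle a new label, consisting of its ignore mark and its three records. Give each edge a new type, consisting of its cells and the new labels of its triangles. Their frequencies in the tree define $\mathcal T'$.

Let $H_{\rm rec}$ be the sum over ports, weighted by density, of the entropy of the record. By Claim 17(b) and data processing,
$$H_\rho(\mathcal T')\ge H_{\rm rec}-K_{\rm t}(\pi_1).$$

The new type of an edge contains the *incoming* records, at the slots opposite to its own. These include the incoming seeds. By Claim 17(c), the weighted entropy of the incoming records is at most $2H_{\rm rec}-K_{\rm e}(\pi_0)$.

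The rest of the type is determined by the pin, the ignore marks and the seeds of the edge itself. The pin and the marks cost $O(\zeta\log\frac1\zeta)$. By Claim 17(c), the additional cost of the seeds tends to zero as $k\to\infty$. Hence, for small $\zeta$ and large $k$,
$$F_0(\mathcal T')\le2K_{\rm t}(\pi_1)-K_{\rm e}(\pi_0)+\gamma/2\le F_0(\mathcal T)-h(\mathcal T)+\gamma.$$

By Claim 17(a), the new types can be approximated arbitrarily well by rules of bounded radius. In a strong realisation of $\mathcal T$, choose decorations at random and apply such rules, with slowly increasing accuracy. By bounded differences the new type classes are regular. This $\varepsilon$-realises $\mathcal T'$. ∎

## 6 From colourings to templates: proof of Lemma 9

We choose $q$ and $\beta$ large in terms of $\varepsilon$, and then $\eta$ small.

### 6.1 The local limit

Consider the maps $\sigma:E(G)\to\{0,\dots,r\}$ with no triangle monochromatic in a non-zero colour. Give $\sigma$ the weight $e^{-\beta|\sigma^{-1}(0)|}$, and let $Z(G)$ be the total weight. Adding an edge multiplies $Z$ by a factor in $[e^{-\beta},r+1]$.

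Draw $G$ from $P$, and then draw $\sigma$ proportionally to its weight. A.a.s. $|\sigma^{-1}(0)|\le\operatorname{del}_r(G)+O(M/\beta)$.

A triangle is *simple* if it shares no edge with another triangle on the same three classes. With probability at least $1/2$ all of the following hold.

- The graph $G$ has kernel $c$ and maximum degree $O(\sqrt n)$.
- It has $O(M)$ triangles, of which $O(M/q)$ are not simple.
- All but $o(M)$ edges have tree-like neighbourhoods, to any fixed depth.

A *pattern* is a coloured neighbourhood of bounded depth, formed by simple triangles, with marks rounded to some equipartition. Apply the weak regularity lemma repeatedly to the pattern classes, and reorder the vertices within classes accordingly. This is the usual compactness argument for graph limits [19]. It shows that along a subsequence every pattern has a kernel.

There are only $n!=e^{o(M)}$ orderings. So, along a subsequence attaining the lower limit of $\mathbb E_P\operatorname{del}_r/M$, the pigeonhole principle gives sets $\mathcal B_n$ of pairs $(G,\sigma)$ with probability $e^{-o(M)}$ whose members have the properties above and share:

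- the limiting kernels of all patterns;
- the number $m$ of edges, and the number $bM$ of edges of colour $0$;
- the value $zM$ of $\log Z(G)$, up to $o(M)$.

Thus, for any graph $G$ with $m$ edges,
$$|\mathcal B_n|\,P(G)\ge\exp\big((z+\beta b-o(1))M\big).\tag{6}$$
The kernels define a random coloured tree with marks, which we call the *source*.

Define a template $\mathcal T$ with $N$ cells as follows. The label of a simple triangle consists of its three coloured half-trees to depth $R$, with marks rounded to cells. The type of an edge is its neighbourhood to depth $R+1$, rounded in the same way. This is a coloured template, and $b(\mathcal T)$ satisfies the required bound.

For a slot with a given label and side, let $f$ be the density in the source of the marks of its ends, relative to the uniform law on its cells. Let $R_\theta$ be the mean, over uniform marks, of the product of $f$ over the opposite slots of the triangles owned by $\theta$.

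**Claim 18.** *For large $R$ and then large $N$, the following hold.*

(a) *Given the type $\theta$ of an edge, consider the marks of its triangles and the half-trees behind the opposite slots. Their law is within $\eta_\theta$ in total variation of a law with uniform marks and conditionally independent half-trees. In that law, each half-tree depends only on the label and side of its slot and on the marks of the two ends. Moreover, $\sum\nu_\theta\eta_\theta\le\eta$.*

(b) *We have $\sum\nu_\theta\log_+R_\theta\le\eta$.*

*Proof.* By Lemma 10, a uniform pair has a Poisson process of cherries, and the trees on their edges are independent given the marks. We first show that the corresponding law for an edge $x$, with trees taken in $G-x$, is at most $K=(r+1)e^\beta$ times this law.

Select each edge with a small probability $\delta$. Adding a coloured edge multiplies the probability of $(G,\sigma)$ by at most $e^\beta p/(1-p)$. So, given the unselected coloured graph, the selected edges are dominated by $G(n,(K+o(1))\delta p)$.

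Consider the pairs whose cherries show prescribed patterns in the unselected graph. Outside an event of probability $e^{-\Omega(M)}$, they contain no more selected edges than this domination allows, up to an arbitrarily small multiple of $M$. This remains true after conditioning on $\mathcal B_n$. Letting $\delta\to0$ gives the bound $K$.

Approximate this bounded density in $L^1$ by a function of patterns. Then, for large $R$ and $N$, conditioning on $\theta$ makes it nearly constant on average. This gives the conditional independence in (a).

Iterating the bound $K$ shows that the neighbourhood of depth $R+1$ has a density, in all its marks, bounded independently of $N$. By the Lebesgue differentiation theorem, its marks given $\theta$ become uniform as $N\to\infty$. This proves (a).

For (b), let $g_a$ be the average of the corresponding bounded density over the box of marks belonging to the label $a$. Then $f=O(1/g_a)$. The labels with $g_a\le t$ have total density $O(t)$, uniformly in $N$. So $\log_+R_\theta$ is uniformly integrable, and it tends to zero in probability. ∎

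### 6.2 Moving a few edges

Claim 18(a) has an error that need not be small in terms of the size of $\mathcal T$. We remove this error by moving $O_q(\eta)M$ edges.

Fix $D$ and a much larger $L$. Give the edges independent uniform numbers in $[L]$, and give each simple triangle the number of its owner. Include these numbers in the types and labels. Claim 18 remains true for the enlarged template. A *batch* consists of the edges with a given kind and number, and we treat the batches in order of kind.

**The ideal procedure.** We first describe the procedure in the limit. Each edge keeps its type. It either stays where it is, with the triangles it owns, or it moves and picks new slots.

The *history* of a slot is its typed neighbourhood of depth $2D$ in the new structure built by the earlier batches, with the new marks. The *tuple* of an edge consists of its marks and the histories of the opposite slots in the triangles it owns.

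For a type $\theta$ in the current batch we define two measures on tuples.

- Under the probability measure $\Pi_\theta$, the marks are uniform in their cells. The histories are then drawn independently, each from the actual law of a history given the label, side and marks of its slot.
- The measure $\Sigma_\theta$ is the law of the tuple in the source, restricted to the event that none of the opposite slots has moved.

Keep the part $\Sigma_\theta\wedge\Pi_\theta$. The other edges move and release their slots. They receive tuples from $\Pi_\theta-\Sigma_\theta\wedge\Pi_\theta$, using independent samples of released slots with the prescribed histories.

Inductively, the edges of each earlier type have uniform new marks. So the slot marginals of the $\Pi_\theta$ are the actual laws of the histories, and the released slots exactly meet the demand. After the batch, the tuples have law $\Pi_\theta$.

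*The result is close to the tree of $\mathcal T$.* Consider a finite typed tree of diameter at most $2D$, in which distinct owners of triangles lie in distinct batches. Remove the triangles of the last owner. The definition of $\Pi_\theta$ and induction show that this tree has the same density, including marks, as in the tree of the template. Such trees account for all but $O_{D,q}(1/L)$ of the neighbourhoods of depth $D$.

*Few edges move.* Call the component of an edge under the source triangles of earlier batches its *past*. By induction, given the source, the new structures attached to different pasts are independent, and the law of each depends only on that past. Indeed, every decision uses only histories and fresh randomness.

The opposite slots of a source tuple have different pasts. Each past is determined by the numbered half-tree behind its slot and by the label of the slot. So Claim 18(a) applies to the histories, and to the events that the slots have moved.

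For a given label and side, let $\varepsilon_s$ be the fraction of slots that have moved. Let $\eta_s$ be the average of $\eta_\theta$ over their owners. Comparing one factor at a time gives
$$1-\|\Sigma_\theta\wedge\Pi_\theta\|\le\eta_\theta+\sum_s(\varepsilon_s+\eta_s),$$
where the sum is over the opposite slots in the tuple. An edge has at most $q$ slots, and there are fewer than $q^2$ kinds. So the total density of moved edges is $O_q(\eta)$.

**The finite procedure.** For the current batch, round all marks to a much finer partition into $N_*$ cells. Keep each eligible tuple with the ideal probability for its rounded value. Every other edge draws a rounded tuple from the ideal residual law for its type, and this is its demand. The supplies are the released slots with a given rounded history.

All these laws have bounded densities in the marks. So, as $N_*\to\infty$, the kernels of the supplies approach constants in total $L^1$ norm. Make the supplies exactly regular, and of the required sizes, by discarding some slots and adding random dummy edges. Add further dummy edges, belonging to no supply, so that the graph of earlier kinds has a constant kernel $O(c)$. Apply Lemma 11, and then remove all dummies.

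An edge that clashes or uses a dummy is *faulty*. It keeps its chosen position but receives no labelled triangles. If the residual law of a type vanishes, its moved edges take uniform positions and are also faulty.

By Lemma 11(iii), each new tuple attaches conditionally independent samples of the structures around its slots. By bounded differences, all joint patterns of the old and new structures again have kernels.

Let $N_*\to\infty$ and $\tau\to0$, treating earlier batches much more precisely than later ones. The limit then converges to the ideal one on every finite ball, and the density of faulty edges tends to zero. We declare the $o(M)$ untyped source edges faulty as well, and do not move them.

A moved edge that is not faulty closes only the prescribed lower cherries. By Lemma 10, the number of its other cherries is asymptotically Poisson with bounded mean. So, after declaring an arbitrarily small further set of edges faulty and deleting the faulty edges, the new graph $G'$ has $O(M/q)+O_q(\eta)M$ unlabelled triangles.

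Letting $D$, $L$ and the precision grow slowly, we see that a.a.s. $G'$ strongly $\varepsilon$-realises $\mathcal T$.

### 6.3 Counting the outcomes

It remains to show that the graphs $G'$ are not too rare. Index the edges by $[m]$, and regard an input or an output as a list of positions, colours and numbers. For a numbered type put
$$V_\theta=\frac{n^2}{N^2}\prod_{a\text{ owned by }\theta}N^3\rho_a^2.$$
Let $S$ be the set of moved edges.

*Forward probabilities.* Fix the auxiliary randomness used for keeping tuples, for dummies and for rounds. Let $\lambda_\theta$ be the ideal fraction of edges of type $\theta$ that move. Let $\lambda_j$ be the ideal fraction of released slots among those with rounded history $j$.

A demand $\kappa$ is drawn with probability at most $\Pi_\theta(\kappa)/\lambda_\theta$. Apply (2) with $N_*$ cells. On geometric average over the rounds, $\kappa$ has at least
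$$e^{-O_q(1)}\,V_\theta\,\Pi_\theta(\kappa)\prod_j\lambda_j$$
valid pairs. The position of an edge determines its demand.

By concavity of $\lambda\log(1/\lambda)$, the terms $\log(1/\lambda)$ over all moved edges and released slots add up to $O_q(\eta\log\frac1\eta)M$. So the probability of reaching a given output, with a given $S$, by a typical run is at most
$$\exp\big(O_q(\eta\log\tfrac1\eta)M\big)\prod_{i\in S}V_{\theta_i}^{-1}.\tag{7}$$

*Preimages.* Given an output, specify $S$, the faulty edges and the unlabelled triangles. Away from the faulty edges, the type of an edge is now its actual coloured neighbourhood. This follows by induction on the depth, since the labels on the three sides of a triangle agree. Specify the remaining types explicitly.

Now recover the old positions of the moved edges, in order of kind. By Lemma 10, an edge of type $\theta$ has at most $(1+o(1))V_\theta\max(R_\theta,1)$ possible old positions. By Claim 18(b), the number of typical inputs leading to the output with a given $S$ is at most
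$$\exp\Big(O\big(\tfrac{\log q}{q}\big)M+O_q(\eta\log\tfrac1\eta)M\Big)\prod_{i\in S}V_{\theta_i}.\tag{8}$$

The products in (7) and (8) cancel. Forgetting indices and numbers, we obtain at least $e^{-\varepsilon M/2}|\mathcal B_n|$ distinct coloured outputs.

Finally, $G'-S$ is obtained by deleting $|S|$ edges from a graph with $\log Z=(z+o(1))M$. So it has at most $\exp((z+\beta b+o(1))M+\beta|S|)$ admissible colourings with at most $bM$ zeros. Choosing $S$ and its colours costs $\exp(O_q(\eta\log\frac1\eta)M)$. By (6), the graphs $G'$ have total probability at least $e^{-\varepsilon M}$. ∎

This completes the proof of Theorem 3.

## 7 The 0-statement: proof of Theorem 4

Now $r=2$ and $G=G(n,p)$, with $c$ in a fixed compact subset of $(0,\infty)$. Let $\varphi_0$ be a small constant, and let
$$\varphi_*:=\exp\big(-(\log n)^{1/3}\big)\le\varphi\le\varphi_0,\qquad\alpha=\varphi^{38},\qquad\lambda=\lceil\varphi^{-1/4}\rceil.$$

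Each edge independently *requests* red with probability $\alpha$, requests blue with probability $\alpha$, and otherwise requests nothing. Write $\mathcal R$ for the requests.

A *solution* deletes some edges and colours the others without a monochromatic triangle. It pays $\lambda$ for each deleted edge. It pays $1$ for each *violated* request, that is, for each edge coloured against its request. Let $W(G,\mathcal R)$ be the least cost of a solution.

**Lemma 19.** *If $\mathbb E\operatorname{del}_2\big(G(n,(c+\varphi^7)/\sqrt n)\big)\le\varphi^{80}M$, then with probability at least $1-e^{-n}$ we have $W(G,\mathcal R)\le K\varphi\alpha M$, where $K$ is a constant.*

For an edge $x$, let $U_0$ be its set of ends. Obtain $U_{j+1}$ from $U_j$ by adding every vertex that forms a triangle with an edge of $G[U_j]$. Given $\ell$, let $k(x)$ be the number of edges of $G[U_{4\ell+20}]$. Call $G$ *sparse* if no set of $v\le32\ell+162$ vertices spans more than $2v$ edges.

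**Lemma 20.** *Let $1\le\ell\le2\log\log n$, and condition on a fixed pair $x$ being an edge. The probability that $G$ is sparse, $k(x)<\lambda/4$, $W(G,\mathcal R)\le K\varphi\alpha M$, and some optimal solution deletes $x$ is at most*
$$O(\ell)\big(O(\varphi^{1/4})\big)^{2^\ell}+\exp\big(-n^{\Omega(1)}\big).$$

*Proof of Theorem 4.* By a first moment calculation, $G$ is sparse with probability $1-n^{-1/2+o(1)}$. This also holds given that $x$ is an edge.

Assume the hypothesis of Lemma 19, and take $\ell=10$. Given $U_j$, the number of new vertices is dominated by $\operatorname{Bin}(n,|U_j|^2p^2)$. So $k(x)$ has bounded moments of every order. Lemmas 19 and 20 therefore give
$$\mathbb E\operatorname{del}_2(G)=O(\varphi^{256}M)\le(\varphi^2)^{80}M.$$

Start at $c'$ with a small constant $\varphi$. Repeatedly replace $\varphi$ by $\max(\varphi^2,\varphi_*)$. Each step lowers the density parameter by $\varphi^7$, and these losses add up to less than $c'-c$. So the hypothesis of Lemma 19 holds at $c$ with $\varphi=\varphi_*$.

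Now take $\ell=\lceil\log_2\log n\rceil$. A.a.s. $G$ is sparse and all codegrees are at most $\log n$. The proof of Lemma 20 shows that each $U_j$ then spans at most $2|U_j|$ edges. Hence
$$k(x)\le\exp\big(O((\log\log n)^2)\big)<\lambda/4$$
for every edge $x$. The bound in Lemma 20 is $o(n^{-2})$. So a.a.s. an optimal solution deletes no edge. ∎

### 7.1 Satisfying most requests: proof of Lemma 19

We adapt Friedgut's idea [12] of replacing conditions on single variables by ordinary constraints.

Up to an error $O(\alpha^2M+\sqrt M)$ in expectation, we may replace $\mathcal R$ by $\alpha cM$ independent requests, each with a uniform edge and a uniform colour.

A *test* is a uniform triple of vertices. A solution fails the test, and pays $1$, if for some colour each of its three pairs has a cherry in that colour.

With probability $1-O(\varphi)$, the graph $G$ has $\Theta(M)$ edges and maximum degree $O(\sqrt n)$, and its codegrees satisfy $\sum_{u\ne v}d(u,v)^6\le n^2/\varphi$. Fix such a graph, and any collection of requests and tests.

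Costs are integers. So one more request raises the optimum by $1$ if every optimal solution violates it, and otherwise leaves the optimum unchanged. Suppose that the first case has probability at least $\varphi$. Then some set of at least $\varphi e(G)$ edges has one and the same colour in all optimal solutions.

Let $A$ be the adjacency matrix of this set, and let $d_A$ denote its codegrees. The largest eigenvalue of $A$ is at least the average degree, so
$$\sum_{u,v,w}d_A(u,v)\,d_A(v,w)\,d_A(w,u)=\operatorname{tr}A^6=\Omega(\varphi^6n^3).$$
Triples with a repeated vertex contribute $O(n^{5/2}/\varphi)$. The squares of the other terms add up to at most $n^3/\varphi$. By Cauchy–Schwarz, a fraction $\Omega(\varphi^{13})$ of the triples fail in every optimal solution.

Thus $\varphi^{-14}$ new tests raise the optimum with probability at least $1-\varphi$. Replacing the requests by tests, one at a time, gives
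$$\mathbb EW(G,\mathcal R)\le\mathbb EW(G,\ c\varphi^{24}M\text{ tests})+O(\varphi\alpha M).\tag{9}$$

Let $G''=G(n,p'')$ be independent of $G$, where $p''=(7c)^{1/3}\varphi^8/\sqrt n$. We couple the tests with the triangles of $G''$, as in Riordan [26].

Examine the triples in turn, and let $E$ be the union of the triangles found so far. By Harris's inequality, the next triple $T$ is a triangle with conditional probability at least
$$p''^3\Big(1-\sum_{T'}p''^{\,|E(T')\setminus(E(T)\cup E)|}\Big),$$
where $T'$ runs over the triples sharing a pair with $T$. Since $E\subseteq G''$, the sum has expectation at most $3n(2p'')^2=O(\varphi^{16})$. So there is a coupling in which, in expectation, all but $O(\varphi^{40}M)$ tests are triangles of $G''$.

Take a colouring of $G\cup G''$ with the fewest deleted edges, and restrict it to $G$. Consider a test that is a triangle of $G''$ with no deleted edge. It does not fail, since otherwise its three edges would all have the opposite colour. By Cauchy–Schwarz and the hypothesis, the expected number of triangles of $G''$ with a deleted edge is $O(\varphi^{40}M)$.

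Hence the right side of (9) is $O(\varphi\alpha M)$, and (1) completes the proof. ∎

### 7.2 Restoring an edge: proof of Lemma 20

Write $k=k(x)$, and assume the first three conditions of the lemma.

**The structure around $x$.** Every vertex of $U_{4\ell+20}$ outside $U_0$ is joined to both ends of a chosen parent edge. Call the remaining edges, other than $x$, *extra*.

There are at most three extra edges. Otherwise take the first four, and close their ends under taking parents. The result is a union of at most eight chains of ancestors, and it spans at least $2v+1$ edges on its $v$ vertices. This contradicts sparseness.

So there is an $i$ such that levels $i+1,\dots,i+\ell+4$ contain no extra edge. Put $B=G[U_i]$. Every subgraph of $B$ has at most twice as many edges as vertices. Such a graph satisfies $B\not\to(K_3)$, by the deterministic part of the Rödl–Ruciński 0-statement [23, Theorem 3.2].

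Call the edges first appearing at levels $i,\dots,i+\ell$ *upper*. Their triangles with a vertex of the next level are their *child triangles*.

Each child triangle $uvw$ of an edge $uv$ of level $i+\ell$ determines a *unit*, where $u<v$. The unit consists of the following edges, with prescribed colours:

- the edge $uw$, red;
- the edge $wz$, blue, for each child triangle $uwz$;
- the edge $wy$, red, for each child triangle $wzy$ of such an edge $wz$;
- the corresponding edges starting from $vw$, with the colours exchanged.

The edges $wy$ are the *leaves*. Let $G^-$ be $G$ without $B$, the upper edges and the units.

For each leaf $wy$ with at most $\sqrt{\log n}$ cherries $wy'y$ in $G^-$, reset the request of every such $wy'$ to the colour opposite to that of the leaf. Call the new requests $\mathcal R'$. At most $k$ requests have changed.

A unit *fails* for a solution if one of its reset requests is violated, or if one of its leaves has more than $\sqrt{\log n}$ cherries.

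**Putting units back.** Initially all units are *live*. An upper edge is *flexible* if each of its child triangles has a flexible child edge or belongs to a live unit.

The *base* consists of $G^-$, the units that are not live, and the inflexible upper edges. Take a canonical optimal solution for the base, using only the requests $\mathcal R'$ on $G^-$. If some live unit fails, declare one such unit no longer live and repeat. Stop if an upper edge of $B$ becomes inflexible. This can happen only after at least $2^\ell$ failures.

Suppose that the procedure ends with no live unit failing. Colour $B$ without a monochromatic triangle, and give the live units their prescribed colours. Give each remaining flexible edge a colour different from that of its sibling, if the sibling is coloured. Every triangle not contained in the base is then safe. Hence
$$W(G,\mathcal R)\le W(G-x,\mathcal R)+3k<W(G-x,\mathcal R)+\lambda,$$
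so no optimal solution deletes $x$. It remains to bound the probability of $2^\ell$ failures.

**Weights.** For a graph $G^-$ with requests, let $g_0(w,y)=e^{c^2}$ if $wy$ has no cherry, and $g_0(w,y)=0$ otherwise. For a colour $\chi$, let
$$g_\chi(w,y)=\prod_{y'}\alpha^{-1}\mathbf 1[wy'\text{ requests }\chi],$$
where $y'$ runs over the common neighbours of $w$ and $y$. If there are more than $\sqrt{\log n}$ of them, put $g_\chi(w,y)=1$. All these functions are at most $n^{o(1)}$.

For $G(n,p)$ with ordinary requests, the following hold with probability $1-\exp(-n^{\Omega(1)})$, for some $\varepsilon_n=n^{-\Omega(1)}$.

1. For all $u\ne v$, we have $\sum_wg_0(u,w)g_0(v,w)\le(1+\varepsilon_n)n$.
2. For distinct non-adjacent $w,z$ and $g\in\{g_0,g_\chi\}$, we have $p\sum_{y\in N(z)}g(w,y)\le c^2+\varepsilon_n$. For adjacent $w,z$, this quantity is $O(1/\alpha)$ when $g=g_\chi$.
3. For all $y$, we have $\sum_wg_\chi(w,y)\le2n$ and $\sum_{w\ne y}d(w,y)^2=O(n)$. At most $\varphi n$ vertices $w$ have $d(w,y)>\sqrt{\log n}$.

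To see this, expose the stars at the fixed vertices. Their sizes and request frequencies have relative error $n^{-\Omega(1)}$, and all codegrees are at most $n^{1/8}$. Apart from a negligible number of terms, the summands are then independent, and Hoeffding's inequality applies. The means follow from the Poisson approximation and from $\mathbb Eg_\chi=1+n^{-\Omega(1)}$.

Fix $i$, and condition on the exploration up to $B$. The outside vertices remain independent, each conditioned to form no triangle with an edge of $G[U_{i-1}]$.

Adding one edge multiplies the probability of a graph by $\bar p=p/(1-p)$. Resetting the requests at a leaf has density $g_\chi$. So we may compute probabilities as follows. Draw $G^-$ from the conditional law of $G-B$, with ordinary requests. Then sum over the possible upper edges and units, with weight
$$\bar p^{\,\#\text{added edges}}\prod_{\text{upper edges and non-leaves}}e^{-c^2}g_0\ \prod_{\text{leaves}}g_\chi .$$

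The conditioning has probability $e^{-O(k)}$, and the sum of the weights is always at most $\exp(n^{o(1)})$. So we may assume that $G^-$ satisfies 1–3.

Now sum from the leaves upwards. For example, the possible leaves below an edge $wz$ contribute at most
$$e^{-c^2}\prod_{y\in N(z)}\big(1+\bar p\,g_\chi(w,y)\big)\le1+O(\varepsilon_n).$$
By 1 and 2, the total contribution below any edge is likewise at most $1+e^{O(\ell)}\varepsilon_n$. The remaining product of $g_0$ over the upper edges of $B$ has mean $1+o(1)$, by the independence of the outside vertices.

**The weight of a failure.** Fix a solution that violates $O(\varphi\alpha M)$ requests, and an upper edge $uv$ of level $i+\ell$. Mark one failing leaf and sum over the rest of the unit. The failing units on $uv$ then have total weight at most
$$O(n^{-2})\sum_{w,y}d(u,y)\,g_\chi(w,y)\,\mathbf 1[wy\text{ fails}],$$
plus the corresponding term for $v$.

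By 3, the terms with $d(u,y)>\varphi^{-1/2}$ contribute $O(\sqrt\varphi)$, and so do the other leaves with too many cherries. By 2, each violated request $wy'$ accounts for $O(\sqrt n/\alpha)$ of $\sum g_\chi$. So the remaining terms contribute
$$O(n^{-2})\cdot\varphi^{-1/2}\cdot\varphi\alpha M\cdot\sqrt n/\alpha=O(\sqrt\varphi).$$

Every solution used by the procedure costs at most $W(G,\mathcal R)+k=O(\varphi\alpha M)$. It is determined by $G^-$ with its requests, the upper edges, and the units that failed earlier. In particular, it does not depend on the live units.

Distinguish the first $2^\ell$ failing units, in order. First sum over all other units. Then sum over the distinguished units in reverse order. Each has at most $\lambda$ choices for its upper edge, and weight $O(\sqrt\varphi)$ on that edge. Finally, sum over the upper edges. The result is at most
$$2\big(O(\lambda\sqrt\varphi)\big)^{2^\ell}=2\big(O(\varphi^{1/4})\big)^{2^\ell}.$$
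There are $O(\ell)$ choices of $i$, and the lemma follows. ∎

## 8 Concluding remarks

The proof does not give the value of $C$. The graph $G(n,c/\sqrt n)$ has about $c^2/3$ triangles per edge. It is natural to ask whether $C^2/3$ equals the $2$-colourability threshold of random $3$-uniform hypergraphs, which exists by [30], or whether colourings that favour a vertex partition do better.

Theorem 3 holds for any number of colours. The restriction to two colours comes from Section 7, where many edges of a forced colour make a fresh triangle uncolourable. A version of Theorem 4 for $r\ge3$ would give a limiting constant for $G(n,p)\to(K_3)_r$.

It would also be interesting to extend both steps to other strictly $2$-balanced graphs, and to the asymmetric and hypergraph problems of [17].
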